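\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bbR{{\mathbb R}}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cP{\mathcal P}

\begin{document}


\title[Restriction to curves with variable coefficients]
{Uniform estimates for Fourier restriction to curves with variable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Knapp examples determine the $L^p\to L^q$ norm of an oscillatory integral operator from $\bbR$ to $\bbR^d$, however degenerate its phase. For smooth phases this holds up to a factor $\lambda^\epsilon$ when $q\geq\min(p,2)$. For polynomial phases it holds uniformly, with no loss, when $q>\max(p,p')$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi(x,t)$ be a smooth real function and $Q(x,t)$ a real polynomial, where $x\in\bbR^d$ and $t\in\bbR$. Given a bounded measurable $\Omega\subset\bbR^d$ and exponents $p,q$, put
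\begin{equation*}
Tf(x)=\int_0^1 e^{i\Phi(x,t)}\,|Q(x,t)|^{1/q}f(t)\,dt ,
\end{equation*}
and write $\|T\|$ for the norm of $T:L^p[0,1]\to L^q(\Omega)$. If $\Phi(x,t)=x\cdot\gamma(t)$, then $T$ is a weighted Fourier extension operator for the curve $\gamma$. In general the curve $t\mapsto\nabla_x\Phi(x,t)$ changes with $x$, and we impose no curvature condition on it.

For an interval $I\subset[0,1]$ and $y\in\Omega$, let
\begin{equation*}
B_I(y,A)=\Big\{x\in\Omega:\ |I|\,\sup_{t\in I}|\partial_t\Phi(x,t)-\partial_t\Phi(y,t)|\leq A\Big\}.
\end{equation*}
Let $Q_I(x)=\sup_{t\in I}|Q(x,t)|$ and $d\mu_I=Q_I(x)\,dx$. Testing $T$ on the Knapp examples $e^{-i\Phi(y,t)}\chi_I(t)$ produces the numbers
\begin{equation*}
k(I)=|I|^{1/p'}\sup_{y\in\Omega}\mu_I\big(B_I(y,1)\big)^{1/q}.
\end{equation*}
With $I$ running over the dyadic subintervals of $[0,1)$, define
\begin{equation*}
K=\sup_I k(I)\quad\text{if }p\leq q,\qquad
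K=\sup_{\delta}\Big(\sum_{|I|=\delta}k(I)^s\Big)^{1/s}\quad\text{if }\frac1s=\frac1q-\frac1p>0 .
\end{equation*}
Our main result is that $K$, which involves no oscillation, gives the size of $\|T\|$:

\begin{theorem}\label{smooth}
Suppose $\Omega=[0,1]^d$, $Q=1$, and $\Phi=\lambda\Phi_0$, where $\Phi_0$ is any smooth real function and $\lambda\geq2$. If $1<p\leq\infty$ and $\min(p,2)\leq q<\infty$, then for every $\epsilon>0$
\begin{equation*}
c(q)\,K\leq\|T\|\leq C(\Phi_0,p,q,\epsilon)\,\lambda^{\epsilon}K .
\end{equation*}
\end{theorem}

\noindent For $d=1$ and $p=q=2$ the decay of $\|T\|$ was found by Phong and Stein \cite{PS1} for analytic phases and by Rychkov \cite{R} for smooth ones; see \cite{X} for other values of $p=q$. For $d\geq2$, sharp estimates were known for nondegenerate phases (\cite{H}, \cite{BL}, \cite{BOS}), for particular singularities (for example \cite{BS}), and for classes of homogeneous phases (\cite{Tg}, \cite{GPT}, \cite{Xu}). As far as we know the general case was open, even for $d=p=q=2$. Theorem \ref{smooth} is an oscillatory counterpart of the theorem of Tao and Wright \cite{TW} on averages along curves. It follows from a statement that is uniform over polynomial phases:

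\begin{theorem}\label{poly}
Suppose that $\Phi$ and $Q$ are polynomials of degree at most $N$, and that $\Omega$ is bounded and is a Boolean combination of at most $N$ sets defined by polynomial inequalities of degree at most $N$.

{\bf (a)} If $1<p<\infty$ and $\max(p,p')<q<\infty$, then there is $C=C(d,N,p,q)$ such that
\begin{equation*}
C^{-1}K\leq\|T\|\leq C\,K .
\end{equation*}

{\bf (b)} If $1<p\leq\infty$, $\min(p,2)\leq q<\infty$, and $|\partial_t\Phi|\leq\lambda$ on $\Omega\times[0,1]$ with $\lambda\geq2$, then for every $\epsilon>0$ there is $C=C(d,N,p,q,\epsilon)$ such that
$C^{-1}K\leq\|T\|\leq C\lambda^\epsilon K$.
\end{theorem}

\noindent Part (a) yields a variable coefficient form of the restriction theorem for affine arclength measure.

\begin{theorem}\label{affine}
Let $d\geq2$ and $D=d(d+1)/2$. Let $\Phi$ be a real polynomial of degree at most $N$ on $\bbR^d\times\bbR$, and put $L=\det(\nabla_x\partial_t\Phi,\dots,\nabla_x\partial_t^d\Phi)$. If $1<p<D+1$ and $\frac1p+\frac Dq=1$, then for compactly supported $f$
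\begin{equation*}
\Big\|\int_\bbR e^{i\Phi(x,t)}\,|L(x,t)|^{1/q}f(t)\,dt\Big\|_{L^q(\bbR^d)}\leq C(d,N,p)\,\|f\|_{L^p(\bbR)} .
\end{equation*}
\end{theorem}

\noindent The case $\Phi=x\cdot\gamma(t)$ is Stovall's theorem \cite{St}, which followed \cite{Dr} and \cite{DW}. Oberlin \cite{O} proved the same inequality, for $p<d+2$, for simple curves satisfying a monotonicity condition. His curves need not be polynomial, so his result is not contained in ours. For damped operators with $d=1$ see \cite{PS2}. The moment curve shows that $p=D+1$ is inadmissible in Theorem \ref{affine} (see \cite{ACK}), and hence that $q=p$ is inadmissible in Theorem \ref{poly}(a). We do not treat $q<\min(p,2)$, and we do not know exactly when the factor $\lambda^\epsilon$ can be removed.

As an example of the computation of $K$, let $\Phi_0=\sum_{j=1}^d x_j^{a_j}t^j$ with positive integers $a_j$. Integrating successively in $x_1,\dots,x_d$ shows that
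$|B_I(y,1)|\leq C\prod_j\min\{1,(\lambda|I|^j)^{-1/a_j}\}$. The two sides are comparable when $y=0$ and $0\in I$. So for $p\leq q$ the quantity $K$ in Theorem \ref{smooth} is comparable to
\begin{equation*}
\sup_{0<\delta\leq1}\ \delta^{1/p'}\prod_{j=1}^d\min\big\{1,(\lambda\delta^j)^{-1/(a_jq)}\big\}.
\end{equation*}

The proof starts from the broad--narrow decomposition of Bourgain and Guth \cite{BG}, which was applied to curves in \cite{HL} and to degenerate operators in \cite{Xu}. The new ingredient is Lemma \ref{large}, which says that the set where a broad term is large has essentially no more measure than a single ball $B_I(y,A)$. Its proof combines a large values argument of Hal\'asz--Montgomery type with o-minimal geometry; o-minimality was applied to scalar oscillatory integrals in \cite{BGZZ}. The removal of $\lambda^\epsilon$ in (a) borrows ideas from the refined estimates of \cite{MVV} and the $\epsilon$-removal argument of \cite{Tao}.

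The three theorems are proved in \S2, assuming four lemmas which are established in \S3.

\section{Proofs of the theorems}

Until we come to Theorem \ref{smooth}, the hypotheses of Theorem \ref{poly} are in force. We use a power of two $M\geq2N$, to be fixed later in terms of the other parameters. Implied constants may depend on $d,N,p,q,M$, but the exponents we introduce do not depend on $M$. Dyadic intervals are half-open, and $SI$ is the concentric dilate of $I$ by $S$. If $P$ is a polynomial of degree at most $N$ and $S\geq1$, then
\begin{equation}\label{markov}
|I|\sup_I|P'|\lesssim\sup_I|P|\lesssim\frac1{|I|}\int_I|P|,\qquad \sup_{SI}|P|\lesssim S^N\sup_I|P| .
\end{equation}
Note also that $K$ is the least constant such that, for all $\delta$ and all $a_I\geq0$,
\begin{equation}\label{holder}
\Big(\sum_{|I|=\delta}k(I)^qa_I^q\Big)^{1/q}\leq K\,\|(a_I)\|_{\ell^p}.
\end{equation}

The lower bounds are immediate. Let $h_I=|I|^{-1/p}e^{-i\Phi(y,\cdot)}\chi_I$. If $x\in B_I(y,1)$, then $\Phi(x,\cdot)-\Phi(y,\cdot)$ varies by at most $1$ on $I$. Also $|Q(x,\cdot)|\geq Q_I(x)/2$ on a fixed proportion of $I$, by \eqref{markov}. Hence $\|Th_I\|_q\gtrsim k(I)$ for a suitable $y=y_I$, and this settles the case $p\leq q$. If $2\leq q<p$, Khintchine's inequality gives signs for which
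\begin{equation*}
\Big\|T\sum_{|I|=\delta}\pm a_Ih_I\Big\|_q^q\gtrsim\sum_{|I|=\delta}a_I^q\,k(I)^q ,
\end{equation*}
so $\|T\|\gtrsim K$ by \eqref{holder}. This argument does not require $\Phi$ to be a polynomial.

For the upper bounds, write $T_If=T(f\chi_I)$. Let $\cD_n(I)$ be the set of dyadic subintervals of $I$ of length $M^{-n}|I|$, and let $\cD_n=\cD_n([0,1))$. Let $\cP$ be the space of real polynomials of degree at most $N$ vanishing at $0$, identified with $\bbR^N$ through the coefficients. If $I=[a,a+|I|)$, put $f^I(s)=f(a+|I|s)$ and define $c_I(x)\in\cP$ by
\begin{equation*}
c_I(x)(s)=\Phi(x,a+|I|s)-\Phi(x,a).
\end{equation*}
Then
\begin{equation}\label{metric}
|c_I(x)-c_I(y)|\sim|I|\sup_{t\in I}|\partial_t\Phi(x,t)-\partial_t\Phi(y,t)| .
\end{equation}
In particular $B_I(y,2A)$ is covered by $O(1)$ sets $B_I(y',A)$. Put
\begin{equation*}
m_I(A)=\sup_{y\in\Omega}\mu_I\big(B_I(y,A)\big).
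\end{equation*}

For $g\in L^1[0,1]$, an interval $E\subset[0,1]$, and $\xi\in\cP$, let
\begin{equation*}
\cE_Eg(\xi)=\sup\Big\{\Big|\int_Ee^{i\xi(s)}\psi(s)g(s)\,ds\Big|:\ \|\psi\|_{C^{N+1}(\bbR)}\leq1\Big\}.
\end{equation*}
Let $\beta g(\xi)$ be the $2N$th largest of the numbers $\cE_Eg(\xi)$, $E\in\cD_1$. This is a continuous function of $\xi$. The broad terms are
\begin{equation*}
\beta_If(x)=(\beta f^I)\big(c_I(x)\big),\qquad G_If=|I|\,Q_I^{1/q}\,\beta_If .
\end{equation*}
For an exponent $r\in(1,2]$, to be chosen in terms of $p$ and $q$, write $\langle f\rangle_I=(|I|^{-1}\int_I|f|^r)^{1/r}$. Then $\beta_If\leq\langle f\rangle_I$ and $\|G_If\|_q^q=|I|^q\int_\Omega(\beta_If)^q\,d\mu_I$.

\begin{lemma}\label{broad}
For every dyadic $I$,
\begin{equation*}
|T_If|\leq 5N\max_{J\in\cD_1(I)}|T_Jf|+C\,G_If .
\end{equation*}
\end{lemma}

\begin{lemma}\label{large}
Suppose $\langle f\rangle_I\leq1$ and $A\geq1$. Then the set
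\begin{equation*}
X=\{x\in\Omega:\beta_If(x)>A^{-1/r'}\}
\end{equation*}
is covered by $O(A^N)$ sets $B_I(y,1)$, and
\begin{equation*}
\mu_I(X)\lesssim(\log 2A)^{N+1}\,m_I(A).
\end{equation*}
\end{lemma}

\begin{lemma}\label{growth}
There is $c=c(N)>0$ such that, if $A\geq1$ and $\delta\leq cA^{-1/2}$ is a power of two, then
\begin{equation*}
|I|^{q/p'}m_I(A)\lesssim(1+A\delta)\,\delta^{1-q/p'}\sum_{J\subset I,\ |J|=\delta|I|}k(J)^q .
\end{equation*}
\end{lemma}

\noindent When $p\leq q$, the choices $\delta\sim A^{-1}$ and $\delta\sim A^{-1/2}$ in Lemma \ref{growth} give
\begin{equation}\label{sigma}
|I|^{q/p'}m_I(A)\lesssim K^qA^{\sigma},\qquad \sigma=\min\Big\{\frac q{p'},\ \frac12+\frac q{2p'}\Big\}.
\end{equation}
Iterating Lemma \ref{broad} gives, for every $n_0$,
\begin{equation}\label{iterate}
|T_If|\leq(5N)^{n_0}\max_{J\in\cD_{n_0}(I)}|T_Jf|+C\sum_{n<n_0}(5N)^n\max_{J\in\cD_n(I)}G_Jf .
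\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{poly}(b).}
Take $r=\min(p,2)$. Choose $M$ with $5N\leq M^\epsilon$, and let $n_0$ be least with $M^{n_0}\geq2\lambda$. Then $(5N)^{n_0}\lesssim\lambda^\epsilon$. If $J\in\cD_{n_0}$, then $B_J(y,1)=\Omega$, and so $\|T_Jf\|_q\leq k(J)\|f\|_{L^p(J)}$. By \eqref{holder}, the first term of \eqref{iterate}, with $I=[0,1)$, has $L^q$ norm $O(\lambda^\epsilon K\|f\|_p)$. It is therefore enough to show that for each $n$
\begin{equation}\label{level}
\sum_{I\in\cD_n}\|G_If\|_q^q\lesssim(\log2\lambda)^{N+2}K^q\|f\|_p^q .
\end{equation}

We have $\mu_I(\Omega)=m_I(2\lambda)$ and $|I|^{1/p}\langle f\rangle_I\leq\|f\|_{L^p(I)}$. So Lemma \ref{large}, summed over the level sets of $\beta_If$, gives
\begin{equation*}
\|G_If\|_q^q\lesssim(\log2\lambda)^{N+1}\,\|f\|_{L^p(I)}^q\sum_{A}A^{-q/r'}|I|^{q/p'}m_I(A),
\end{equation*}
where $A$ runs over the powers of two in $[1,4\lambda]$. If $p\leq q$, then $r'\sigma\leq q$. Thus each term of the last sum is $O(K^q)$ by \eqref{sigma}, and \eqref{level} follows.

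If $2\leq q<p$, then $r=2$. Lemma \ref{growth} with $\delta\sim A^{-1/2}$ bounds the term with index $A$ by a multiple of
\begin{equation*}
\delta^{q/p}\sum_{J\subset I,\ |J|=\delta|I|}k(J)^q .
\end{equation*}
For fixed $A$, apply \eqref{holder} to the numbers $a_J=\delta^{1/p}\|f\|_{L^p(I)}$, where $J\subset I\in\cD_n$. Their $\ell^p$ norm is $\|f\|_p$, so \eqref{level} holds in this case too.

\medskip
\noindent{\bf Proof of Theorem \ref{poly}(a).}
Since $q>\max(p,p')$, we have $p'\sigma<q$ and $2\sigma<q$. Fix $r\in(1,2]$ with $r<p$ and $r'\sigma<q$. Put
\begin{equation*}
\tau=\frac1p-\frac1q,\qquad a_I(f)=|I|^{1/p}\langle f\rangle_I\leq\|f\|_{L^p(I)} .
\end{equation*}
By Lemma \ref{large} and \eqref{sigma} there is $\kappa>0$ such that, for $u\geq\langle f\rangle_I$ and $0<\alpha\leq1$,
\begin{equation*}
|I|^{q/p'}\mu_I\{\beta_If>\alpha u\}\lesssim K^q\alpha^{-q+\kappa q}.
\end{equation*}
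Summing over level sets, we get
\begin{equation}\label{tail}
\big\|G_If\cdot\chi_{\{\beta_If\leq\alpha u\}}\big\|_q\lesssim K\alpha^\kappa|I|^{1/p}u ,
\end{equation}
and in particular $\|G_If\|_q\lesssim Ka_I(f)$. We require $5N<M^{1/p'}$ and $5N\leq M^{\tau/2}$. Since $|T_Jf|\leq Q_J^{1/q}|J|^{1/p'}\|f\|_p$, the first term of \eqref{iterate} then tends to $0$ as $n_0\to\infty$. Hence
\begin{equation}\label{series}
|T_If|\lesssim\sum_{n\geq0}(5N)^n\max_{J\in\cD_n(I)}G_Jf ,
\end{equation}
\begin{equation}\label{series2}
\|T_If\|_q\lesssim K\sum_{n\geq0}(5N)^n\Big(\sum_{J\in\cD_n(I)}a_J(f)^q\Big)^{1/q}.
\end{equation}
Because of the factors $(5N)^n$, we will apply \eqref{series2} only to functions living on a limited range of scales. A separate argument will show that distant ranges hardly interact.

Call $b=|J|^{1/p'}Q_J^{1/q}\chi_{B_J(y,1)}$ a {\it bump} on the dyadic interval $J$. Thus $\|b\|_q\leq K$. Let $\Delta(J,J')$ be the length of the smallest interval containing $J\cup J'$. Say that $J$ and $J'$ are {\it $R$-close} if $\Delta(J,J')\leq R\min(|J|,|J'|)$, and {\it $R$-far} otherwise.

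\begin{lemma}\label{overlap}
There is $\kappa_1=\kappa_1(N,p,q)>0$ such that, if $R\geq1$ and $b_0,\dots,b_N$ are bumps on pairwise $R$-far intervals, then
\begin{equation*}
\|\min_ib_i\|_q\lesssim KR^{-\kappa_1}.
\end{equation*}
\end{lemma}

Call $h$ an {\it atom} on the dyadic interval $I$ if $|h|\leq|I|^{-1/p}\chi_I$. For an atom, the $n$th term of \eqref{series} has $L^q$ norm $O(KM^{-n\tau/2})$, so $\|Th\|_q\lesssim K$. We need a more precise statement. Let $C_1=2/\tau+Nr'/\kappa$. We claim that for each $\Lambda\geq2$
\begin{equation}\label{atom}
|Th|\leq C\max_{b\in\cB_h}b+e_h,\qquad\|e_h\|_q\lesssim K/\Lambda ,
\end{equation}
where $\cB_h$ consists of $O(\Lambda^{C_1})$ bumps on intervals $J\subset I$ with $|J|\geq\Lambda^{-C_1}|I|$.

To see this, put into $e_h$ the terms of \eqref{series} with $M^n>\Lambda^{2/\tau}$. For the other $n$ and for $J\in\cD_n(I)$, take $u=|I|^{-1/p}$ and $\alpha=\Lambda^{-1/\kappa}$. Put into $e_h$ the part of $G_Jh$ where $\beta_Jh\leq\alpha u$. By \eqref{tail}, these parts have total norm $O(K/\Lambda)$. By Lemma \ref{large}, the rest of $G_Jh$ is supported on $O(\alpha^{-Nr'})$ sets $B_J(y,1)$, and there it is at most $M^{-n/p}|J|^{1/p'}Q_J^{1/q}$. Since $\sum_n(5N)^nM^{-n/p}<\infty$, this proves \eqref{atom}.

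Now suppose $\|f\|_p\leq1$. For almost every $t$, let $I(t)$ be the largest dyadic subinterval $I$ of $[0,1)$ which contains $t$ and satisfies $|f(t)|\leq|I|^{-1/p}$. The functions $h_I=f\chi_{\{t:\,I(t)=I\}}$ are atoms with disjoint supports, and their sum is $f$. The atom on $[0,1)$ contributes $O(K)$ to $\|Tf\|_q$, and we discard it. Every other atom satisfies $|h_I|\sim|I|^{-1/p}$ where it is nonzero. For $j\geq0$, let $f_j$ be the sum of those $h_I$ with $2^{-j-1}<\|h_I\|_p\leq2^{-j}$. There are at most $2^{(j+1)p}$ of them. We will show that $\|Tf_j\|_q/K$ decays geometrically in $j$, which will complete the proof.

First, with $\kappa_2=\min\{1,(p-r)/r\}$,
\begin{equation}\label{morrey}
a_J(f_j)\lesssim2^{-\kappa_2j}\quad\text{for every dyadic }J.
\end{equation}
Indeed, fix a power of two $v$, and consider the atoms of $f_j$ on intervals of length $v|J|$. Each is nonzero on a set of measure $O(2^{-jp}v|J|)$, and at most $\max(1,1/v)$ of them meet $J$. Together they are nonzero on a set of measure $O(v|J|)$, because $\|f\|_p\leq1$. Therefore
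\begin{equation*}
a_J(f_j)^r\lesssim\sum_vv^{-r/p}\min\big\{v,\,1,\,2^{-jp}\max(v,1)\big\}\lesssim2^{-j(p-r)}+2^{-jr}.
\end{equation*}

Fix $j$, and apply \eqref{atom} to each atom of $f_j$ with $\Lambda=2^{(j+1)(p+1)}$. Let $\cB$ be the collection of all the resulting bumps, so that $\#\cB\lesssim\Lambda^{C_1+1}$. Choose $C_2\geq C_1$ with $\kappa_1C_2\geq(N+1)(C_1+1)+1$, and let $R=\Lambda^{C_2}$. Define
\begin{equation*}
H(x)=\max\ \min_{0\leq i\leq N}b_i(x),
\end{equation*}
the maximum being over all $b_0,\dots,b_N\in\cB$ on pairwise $R$-far intervals. (If there are none, $H=0$.) By Lemma \ref{overlap}, $\|H\|_q\lesssim K/\Lambda$.

Let $R_1$ be the power of two in $[2R^2,4R^2)$. If $R_1^{-l-1}<|I|\leq R_1^{-l}$, let $I^*$ be the dyadic interval of length $\min(1,R_1^{1-l})$ containing $I$. Sort the atoms $h_I$ of $f_j$ into {\it groups} according to the pair $(l,I^*)$. The intervals $I$ which are $R_1$-close to a given interval involve at most three values of $l$, and for each $l$ at most three intervals $I^*$. So they involve at most nine groups.

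Given $x$, select up to $N$ bumps from $\cB$ as follows. At each step, take a bump which is largest at $x$ among those whose intervals are $R$-far from the intervals already selected, and stop if there is none. Any $b\in\cB$ whose interval is $R$-far from all the selected intervals then satisfies $b(x)\leq H(x)$.

Suppose instead that a bump in $\cB_{h_I}$ has interval $J$ which is $R$-close to a selected interval $J_0$. Then
\begin{equation*}
\Delta(I,J_0)\leq|I|+\Delta(J,J_0)\leq2R|J|\leq2R^2\min(|I|,|J_0|),
\end{equation*}
so $I$ is $R_1$-close to $J_0$. Hence, apart from the atoms in at most $9N$ groups, every atom satisfies $|Th_I(x)|\leq CH(x)+e_{h_I}(x)$. Letting $g$ run over the sums of the groups, we obtain
\begin{equation*}
|Tf_j|\leq9N\max_g|Tg|+\sum_I(CH+e_{h_I}).
\end{equation*}
The last sum has $L^q$ norm $O(K2^{(j+1)p}/\Lambda)=O(K2^{-j})$.

Each $g$ is supported in an interval $I^*$ and satisfies $|g|\leq R_1^{2/p}|I^*|^{-1/p}$. Choose $\theta\in(0,1/4]$, independent of $j$ and $M$, so small that $R_1^{2\theta/p}\lesssim2^{\kappa_2j/4}$. If $J\in\cD_n(I^*)$, then \eqref{morrey} gives
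\begin{equation*}
a_J(g)\lesssim\min\big\{2^{-\kappa_2j},\,R_1^{2/p}M^{-n/p}\big\}\lesssim2^{-\kappa_2j/2}M^{-n\theta/p}.
\end{equation*}
Also $\sum_{J\in\cD_n(I^*)}a_J(g)^p\leq\|g\|_p^p$. Our last requirement on $M$ is that $10N\leq M^{\theta\tau}$. Then \eqref{series2} gives
\begin{equation*}
\|Tg\|_q^q\lesssim K^q\,2^{-\kappa_2j(q-p)/2}\,\|g\|_p^p .
\end{equation*}
Since $\sum_g\|g\|_p^p\leq1$, we conclude that $\|Tf_j\|_q\lesssim K(2^{-j}+2^{-\kappa_2j(q-p)/(2q)})$, as required.

\medskip
\noindent{\bf Proof of Theorem \ref{smooth}.}
The lower bound was proved above. For the upper bound we may assume that $\lambda$ is large, since $\|T\|\leq1$ and $K$ is bounded below for bounded $\lambda$. Fix an integer $N\geq\max(2d,2/\epsilon)$ and a power of two $\ell\sim\lambda^{-\epsilon}$. Divide $[0,1]^{d+1}$ into dyadic cubes $\Omega'\times I'$ of side $\ell$. On the double of such a cube write $\Phi=\Psi+\rho$, where $\Psi$ is the Taylor polynomial of degree $N$ at the center. Then
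\begin{equation*}
\ell^{|\alpha|}|\partial^\alpha\rho|\leq C_\alpha\lambda\ell^{N+1}\leq C_\alpha'\lambda^{-1}
\end{equation*}
for every multi-index $\alpha$. After multiplication by a cutoff, $e^{i\rho}$ has a Fourier series with boundedly summable coefficients. So the part of $T$ belonging to $\Omega'\times I'$ has norm at most a constant times that of the operator with phase $\Psi$ on $\Omega'\times I'$.

For $I\subset I'$, the ball $B_I(y,1)$ defined by $\Psi$ and $\Omega'$ is covered by $O(1)$ such balls of radius $1/2$. Each of these lies in a ball $B_I(y',1)$ defined by $\Phi$. Thus the numbers $k(I)$ for $\Psi$ are dominated by those for $\Phi$. Rescaling $I'$ to $[0,1]$ multiplies the operator norm and all the $k(I)$ by the same factor. So Theorem \ref{poly}(b) bounds each part by $C\lambda^\epsilon K$. Summing over the cubes gives $\|T\|\leq C\lambda^{(d+2)\epsilon}K$, and $\epsilon$ is arbitrary.

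\medskip
\noindent{\bf Proof of Theorem \ref{affine}.}
The inequality is invariant under affine changes of $t$. So we may assume that $f$ is supported in $[0,1]$ and replace $\bbR^d$ by a large cube $\Omega$. Here $q=Dp'>\max(p,p')$. By Theorem \ref{poly}(a) with $Q=L$ and a larger $N$, it suffices to show that $\mu_I(B_I(y,1))\lesssim|I|^{-D}$.

For $t\in I$, the map $x\mapsto(\partial_t^j\Phi(x,t))_{j=1}^d$ has Jacobian $L(x,t)$. By B\'ezout's theorem it is at most $N^d$-to-one where $L\neq0$. By \eqref{markov} it sends $B_I(y,1)$ into a box with sides $O(|I|^{-j})$, $1\leq j\leq d$. Hence
\begin{equation*}
\int_{B_I(y,1)}|L(x,t)|\,dx\lesssim|I|^{-D}.
\end{equation*}
Now average over $t\in I$ and use \eqref{markov} again.

\section{Proofs of lemmas}

\noindent{\bf Proof of Lemma \ref{broad}.}
By rescaling we may take $I=[0,1)$. Fix $x$ with $Q(x,\cdot)\not\equiv0$. Call $J\in\cD_1$ exceptional if $3J$ contains the real part of a complex zero of $Q(x,\cdot)$, or if $\cE_Jf(c_I(x))>\beta_If(x)$. There are at most $3N+2N$ exceptional intervals, and they account for the first term.

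If $J$ is not exceptional, all zeros of $Q(x,\cdot)$ are at distance at least $|J|/2$ from $2J$. Factoring $Q(x,\cdot)$ shows that $(|Q(x,\cdot)|/Q_I(x))^{1/q}$ has its first $N+1$ derivatives bounded on $2J$ by a constant depending only on $M,N,q$. After multiplying by a cutoff, we may use a fixed multiple of this function as $\psi$. So
\begin{equation*}
|T_Jf(x)|\lesssim Q_I(x)^{1/q}\,\cE_Jf(c_I(x))\leq G_If(x).
\end{equation*}
Summing over $J$ completes the proof.

\medskip
\noindent{\bf Proof of Lemma \ref{large}.}
Here {\it definable} means definable in the structure $\bbR_{\rm an,exp}$, which contains the semialgebraic sets and is o-minimal \cite{DM}. A definable family is the collection of fibers of one definable set. Besides the basic facts about dimension and $C^1$ cell decomposition \cite{vdD}, we use the following two results.

\smallskip
{\bf (I)} (\cite{CLR}) If $\{S_a\}$ is a semialgebraic family of bounded subsets of $\bbR^n$, then the Lebesgue measure $|S_a|$ is a definable function of $a$.

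\smallskip
{\bf (II)} (\cite[\S1]{KP}) There is a constant $C(n)$ with the following property. Given a definable family of bounded subsets of $\bbR^n$, each member can be partitioned into a bounded number of pieces, belonging to a second definable family, such that
\begin{itemize}
\item[(i)] any two points $z,\tilde z$ of a piece are joined within it by a piecewise $C^1$ arc of length at most $C(n)|z-\tilde z|$;
\item[(ii)] after an orthogonal change of coordinates, each piece of positive measure has the form
$\{(z',z_n):z'\in U,\ 0<z_n-\varphi(z')<\omega(z')\}$,
where $U\subset\bbR^{n-1}$ is open, and $\varphi$ and $\varphi+\omega$ are $C^1$ with gradients bounded by $C(n)$.
\end{itemize}

\smallskip
\noindent{\it Step 1: counting large values.} Let $W$ be either $\cP$, with $k=N$, or a member of a fixed definable family of bounded subsets of $\cP$ of dimension at most $k$. We claim that if $Z\subset W$ is $1$-separated and $\beta g>\alpha$ on $Z$, then
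\begin{equation}\label{count}
\#Z\lesssim(\|g\|_2/\alpha)^{2k},
\end{equation}
where the constant may also depend on the family. This is clear if $k=0$, so assume $k\geq1$. Let $\eta$ be a power of two, small in terms of $M$ and $N$.

We may assume that there is a $k$-dimensional subspace $V\subset\cP$ such that
\begin{equation}\label{secant}
{\rm dist}(\xi-\zeta,V)\leq\eta|\xi-\zeta|\qquad(\xi,\zeta\in W).
\end{equation}
For $W=\cP$ take $V=\cP$. Otherwise, split $W$ into boundedly many definable $C^1$ submanifolds. Split each of these into boundedly many definable sets, on each of which all unit tangent vectors to the submanifold lie within $\eta/C(N)$ of a single $k$-dimensional subspace. Then apply (II) to these sets. Integration along the arcs in (i) gives \eqref{secant} on each piece.

For each $\xi\in Z$ there are $N$ intervals $E\in\cD_1$, no two adjacent, with $\cE_Eg(\xi)>\alpha$. So there are dyadic intervals $E_1,\dots,E_N$ of length $\eta$, whose centers $s_i$ are $1/M$-separated, with $\cE_{E_i}g(\xi)>\eta\alpha$. There are $O(1)$ possible choices, so we may assume that the $E_i$ are the same for all $\xi\in Z$.

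The map $\xi\mapsto(\xi'(s_1),\dots,\xi'(s_N))$ is an isomorphism of $\cP$ onto $\bbR^N$, with bounds depending only on $M$ and $N$. On any $k$-dimensional subspace of $\bbR^N$, some $k$ of the coordinates control the norm, with a constant depending only on $N$. So, after renumbering,
\begin{equation*}
\max_{i\leq k}|\xi'(s_i)|\geq c(M,N)|\xi|\qquad(\xi\in V).
\end{equation*}
If $\eta$ is small enough, \eqref{secant} now shows that for any $\xi,\zeta\in W$ there is $i\leq k$ with
\begin{equation}\label{nonstat}
|(\xi-\zeta)'(s)|\geq\tfrac12c(M,N)|\xi-\zeta|\qquad(s\in2E_i).
\end{equation}

Choose $\psi_{\xi,i}$ witnessing $\cE_{E_i}g(\xi)>\eta\alpha$, and smooth cutoffs $\chi_i$ supported in $2E_i$ and equal to $1$ on $E_i$. For $t\in\bbR^k$ put
\begin{equation*}
v_\xi(t)=\prod_{i=1}^ke^{i\xi(t_i)}\psi_{\xi,i}(t_i)\chi_i(t_i),\qquad F(t)=\prod_{i=1}^k(g\chi_{E_i})(t_i).
\end{equation*}
By \eqref{nonstat} and $N+1$ integrations by parts in one of the variables,
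\begin{equation*}
|\langle v_\xi,v_\zeta\rangle|\lesssim(1+|\xi-\zeta|)^{-N-1}.
\end{equation*}
Since $Z$ is a $1$-separated subset of $\bbR^N$, Schur's test shows that the Gram matrix of the $v_\xi$ is bounded on $\ell^2(Z)$. Therefore
\begin{equation*}
(\eta\alpha)^{2k}\,\#Z\leq\sum_{\xi\in Z}\Big|\int Fv_\xi\Big|^2\lesssim\|F\|_2^2\leq\|g\|_2^{2k},
\end{equation*}
which is \eqref{count}.

\smallskip
\noindent{\it Step 2: the covering statement.} Increasing $A$ by a bounded factor, we may assume that $A\geq2$ is a power of two. Let $\alpha=A^{-1/r'}$ and $Y=\{\xi\in\cP:\beta f^I(\xi)>\alpha\}$, so that $X=\Omega\cap c_I^{-1}(Y)$. Let $Y^+$ be the unit neighborhood of $Y$.

Let $g$ be the part of $f^I$ where $|f^I|\leq(2/\alpha)^{1/(r-1)}$. Since $\|f^I\|_r\leq1$,
\begin{equation*}
\|f^I-g\|_1\leq\alpha/2,\qquad\|g\|_2^2/\alpha^2\lesssim\alpha^{-r'}=A .
\end{equation*}
So $\beta g>\alpha/2$ on $Y$. If $|\xi-\zeta|\leq1$, the factor $e^{i(\xi-\zeta)}$ can be cut off and absorbed into $\psi$, so $\beta g(\xi)\lesssim\beta g(\zeta)$. Hence $\beta g\gtrsim\alpha$ on $Y^+$. By \eqref{count}, for $W$ as in Step 1,
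\begin{equation}\label{cover}
Y^+\cap W\ \text{is covered by}\ O(A^k)\ \text{unit balls}.
\end{equation}
With $W=\cP$ and \eqref{metric}, this proves the first assertion of the lemma.

\smallskip
\noindent{\it Step 3: decomposition of the measure.} Let $\nu$ be the image under $c_I$ of the restriction of $\mu_I$ to $\Omega$. Let $w(\xi)=\nu(\{\zeta:|\zeta-\xi|\leq1\})$ and $m=m_I(A)$. By Fubini's theorem and \eqref{metric},
\begin{equation}\label{wbounds}
\mu_I(X)\lesssim\int_{Y^+}w,\qquad w\lesssim m,\qquad\int_Ew\lesssim m\quad\text{if }{\rm diam}\,E\lesssim A .
\end{equation}
Now $w(\xi)$ is the measure of the set
\begin{equation*}
\{(x,s):\ x\in\Omega,\ |c_I(x)-\xi|\leq1,\ 0<s<Q_I(x)\}.
\end{equation*}
This set depends semialgebraically on $\xi$, on the endpoints of $I$, and on the coefficients of the polynomials defining $\Phi$, $Q$, and $\Omega$. By (I), the bounded sets $S=\{u<w\leq2u\}$, $u>0$, therefore belong to a definable family depending only on $d$ and $N$.

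Since $|Y^+|\lesssim A^N$, the region where $w\leq A^{-N}m$ contributes $O(m)$ to $\int_{Y^+}w$. The remaining region is covered by $O(\log A)$ sets $S$ with $u\lesssim m$. So it is enough to show that for each of these
\begin{equation}\label{goal}
u\,|S\cap Y^+|\lesssim(\log A)^Nm .
\end{equation}

Divide $(0,\infty)$ into the following $O(\log A)$ classes:
\begin{itemize}
\item the {\it thin} class $(0,A^{-N}]$;
\item the {\it short} classes $(\ell,2\ell]$, where $\ell$ is a power of two and $A^{-N}\leq\ell<A$;
\item the {\it long} class $(A,\infty)$.
\end{itemize}
Apply (II) to $S$, and discard the pieces of measure zero. Partition the base $U$ of each remaining piece according to the class of $\omega$. Repeat the procedure in $\bbR^{N-1}$ for each part of each base, and so on. After $N$ rounds, $S$ has been partitioned, up to a null set, into $O((\log A)^N)$ open sets. In suitable orthogonal coordinates each has the form
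\begin{equation*}
\Sigma=\{z:\ 0<z_i-\varphi_i(z_1,\dots,z_{i-1})<\omega_i(z_1,\dots,z_{i-1}),\ 1\leq i\leq N\}.
\end{equation*}
Here $\varphi_i$ and $\omega_i$ are $C^1$ functions on the projection of $\Sigma$ to $\bbR^{i-1}$, the gradients of the $\varphi_i$ are bounded, and each $\omega_i$ takes its values in a single class. These sets and functions belong to definable families depending only on $d$ and $N$. Thus \eqref{goal} will follow from
\begin{equation}\label{cell}
u\,|\Sigma\cap Y^+|\lesssim m .
\end{equation}

\smallskip
\noindent{\it Step 4: proof of \eqref{cell}.} If some $\omega_i$ is thin, then $\Sigma$ meets each unit ball in measure $O(A^{-N})$. So $|\Sigma\cap Y^+|\lesssim1$ by \eqref{cover} with $W=\cP$, and \eqref{cell} holds.

Suppose that no $\omega_i$ is thin. Let $\Gamma$ be the set of $i$ for which $\omega_i$ is long, and let $k=\#\Gamma$. Put $\ell_i=A$ for $i\in\Gamma$. For $i\notin\Gamma$, let $(\ell_i,2\ell_i]$ be the class of $\omega_i$. The recursion
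\begin{equation*}
z_i=\varphi_i(z_1,\dots,z_{i-1})+s_i
\end{equation*}
defines an injective map $s\mapsto z$ from the box $\prod_i(0,\ell_i)$ into $\Sigma$. It has Jacobian $1$ and bounded derivatives. Its image thus has measure $\prod_i\ell_i$ and diameter $O(A)$. Since $w>u$ on $\Sigma$, \eqref{wbounds} gives
\begin{equation}\label{ball}
u\prod_{i=1}^N\ell_i\lesssim m .
\end{equation}

On the other hand, use as coordinates on $\Sigma$ the $z_i$ with $i\in\Gamma$, together with the quantities $s_i=z_i-\varphi_i(z_1,\dots,z_{i-1})\in(0,2\ell_i)$ with $i\notin\Gamma$. This change of variables is triangular, injective, and has Jacobian $1$. Fixing the $s_i$, $i\notin\Gamma$, determines a slice $W\subset\Sigma$ of dimension at most $k$. The slices form a definable family depending only on $d$ and $N$. By \eqref{cover}, the projection of $Y^+\cap W$ to the coordinates $(z_i)_{i\in\Gamma}$ has $k$-dimensional measure $O(A^k)$. Integrating in the $s_i$, we find
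\begin{equation*}
|\Sigma\cap Y^+|\lesssim A^k\prod_{i\notin\Gamma}\ell_i=\prod_{i=1}^N\ell_i .
\end{equation*}
With \eqref{ball} this gives \eqref{cell}, and Lemma \ref{large} is proved.

\medskip
\noindent{\bf Proof of Lemma \ref{growth}.}
Let $J$ run over the dyadic subintervals of $I$ of length $\delta|I|$. By \eqref{markov}, $Q_I\lesssim\delta\sum_JQ_J$. So it is enough to cover $B_I(y,A)$ by $O(1+A\delta)$ sets $B_J(y',1)$, for each $J$.

For $x\in B_I(y,A)$, the polynomial $P_x=\partial_t\Phi(x,\cdot)-\partial_t\Phi(y,\cdot)$ is bounded by $A/|I|$ on $I$. By \eqref{markov} it varies on $J$ by $O(A\delta^2/|J|)$, which is at most $1/(4|J|)$ if $c$ is small. Divide $[-A/|I|,A/|I|]$ into $O(1+A\delta)$ intervals of length at most $1/(2|J|)$, and classify $x$ according to which of them contains the value of $P_x$ at the center of $J$. If $x$ and $y'$ are in the same class, then $|P_x-P_{y'}|\leq1/|J|$ on $J$. That is, $x\in B_J(y',1)$.

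\medskip
\noindent{\bf Proof of Lemma \ref{overlap}.}
Let $b_i$ be a bump on $J_i$. Let $S\geq1$ be a power of two with $S^{1/p'+N/q}\sim R^{1/(2p')}$. We consider two cases.

\smallskip
\noindent{\bf Case I:} there are $i\neq j$ with $|J_j|\leq|J_i|$ and $\Delta(J_i,J_j)\leq10S|J_i|$. Since the two intervals are $R$-far, $|J_j|\leq10SR^{-1}|J_i|$. By \eqref{markov}, $Q_{J_j}\lesssim S^NQ_{J_i}$. Therefore
\begin{equation*}
\min(b_i,b_j)\lesssim(S/R)^{1/p'}S^{N/q}\,b_i\lesssim R^{-1/(2p')}\,b_i ,
\end{equation*}
and the conclusion follows.

\smallskip
\noindent{\bf Case II:} $\Delta(J_i,J_j)>10S\max(|J_i|,|J_j|)$ whenever $i\neq j$. Then $J_i$ lies in a dyadic interval $\tilde J_i\subset[0,1)$ of length $S|J_i|$, and the intervals $3\tilde J_i$ are pairwise disjoint. Let $E$ be the intersection of the $N+1$ sets $B_{J_i}(y_i,1)$ that define the bumps. We may assume that $E$ contains a point $y$.

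If $x\in E$, the polynomial $P=\partial_t\Phi(x,\cdot)-\partial_t\Phi(y,\cdot)$ is bounded by $2/|J_i|$ on $J_i$, for every $i$. Unless $P\equiv0$, it has fewer than $N$ zeros. So there is an $i$ such that no zero has its real part in $3\tilde J_i$. For this $i$ we have $\sup_{\tilde J_i}|P|\leq2^N\inf_{\tilde J_i}|P|$. It follows that
\begin{equation*}
E\subset\bigcup_{i=0}^NB_{\tilde J_i}(y,2^{N+1}S).
\end{equation*}
Since $Q_{J_i}\leq Q_{\tilde J_i}$, \eqref{sigma} gives
\begin{equation*}
\int(\min_ib_i)^q\leq\sum_{i=0}^N|J_i|^{q/p'}\,m_{\tilde J_i}(2^{N+1}S)\lesssim K^qS^{\sigma-q/p'} .
\end{equation*}
The exponent $\sigma-q/p'$ is negative because $q>p'$. This proves Lemma \ref{overlap}.

\end{document}
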